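\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The local limit theorem for\\ exponentially mixing diffeomorphisms}
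\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local limit theorems for Birkhoff sums are usually read off from the spectrum of a perturbed transfer operator. We derive one from the decay of two-point correlations. Consider an exponentially mixing smooth or SRB measure of a $C^{1+\alpha}$ diffeomorphism. If it has a zero Lyapunov exponent, assume also a mild bound on the error in Oseledets' theorem. We prove that a H\"older observable satisfies the mixing local limit theorem if and only if it is non-lattice. No spectral gap, Markov structure, tail estimate or multiple mixing is assumed.
\end{abstract}

\section{Introduction}

Take independent copies $X_1,X_2,\dots$ of a centred, non-lattice random variable with variance $\sigma^2$, and write $p_n$ for the centred Gaussian density with variance $n\sigma^2$. The local limit theorem \cite{St} states that, for every bounded interval $I$,
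\[
\sup_{c\in\R}\sqrt n\,\big|P(X_1+\dots+X_n\in c+I)-|I|\,p_n(c)\big|\longrightarrow0 .
\]
It describes events of probability $n^{-1/2}$, which is the size of the error in the Berry--Ess\'een theorem.

For Birkhoff sums $S_n=\sum_{k<n}f\circ T^k$, such a statement requires good bounds on $\esp[e^{i\xi S_n}]$ at every frequency $\xi\ne0$. Dubois \cite{Du}, who controlled small frequencies explicitly for expanding maps by means of complex cones, singled out these bounds as the obstacle to finer results. The published proofs known to us obtain them from the spectrum of a perturbed transfer operator, for the map itself or for an induced map. This has been done for expanding and Anosov maps \cite{RE,GH,AD}, for Young towers \cite{SV,Go,MPT}, for time integrals along hyperbolic flows \cite{DN} and, in the averaging regime, for fast--slow systems \cite{DL}. For partially hyperbolic maps such a spectral theory is usually unavailable. The methods used instead give the central limit theorem \cite{Do04,BG}, sometimes with a rate \cite{LP}, and they rely on quantitative multiple mixing.

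One would like to know how much follows from the decay of correlations itself. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that exponentially mixing smooth measures are Bernoulli, and Maldonado \cite{Ma} extended this to SRB measures. Their arguments give no rate of multiple mixing, and even the central limit theorem is raised as a question in \cite{DDKN}. Here we prove the local theorem in this setting.

Let $T$ be a $C^{1+\alpha}$ diffeomorphism of a compact manifold $M$, and let $\mu$ be an exponentially mixing SRB measure, for instance a smooth one. If $\mu$ has no zero Lyapunov exponent, nothing more is required. Otherwise we ask that the error $e^{o(k)}$ in Oseledets' theorem be almost surely $O(e^{k^\theta})$ for some $\theta<1$. The precise conditions form Assumption \ref{ass}. Let $f$ be a real H\"older function with $\esp[f]=0$, and put $\sigma^2=\lim\esp[S_n^2]/n$. We call $f$ \emph{lattice} if $e^{i\xi f}\,u\circ T=\lambda u$ almost everywhere for some $\xi\neq0$, some constant $\lambda$ and some measurable $u$ with $|u|=1$. A non-lattice observable has $\sigma>0$.

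\begin{theorem}\label{main}
Suppose that Assumption \ref{ass} holds and that $\sigma>0$.
\begin{enumerate}
\item There is $C$ such that $\mu(S_n\in I)\le C(1+|I|)/\sqrt n$ for all $n\ge1$ and all bounded intervals $I$. Moreover,
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}\ \sup_{|I|\ge\ell}\ \frac{\sqrt n}{|I|}\Big|\mu(S_n\in I)-\int_Ip_n\Big|=0 .
\]
\item The observable $f$ is non-lattice if and only if, for all continuous functions $a,b$ and all bounded intervals $I$,
\begin{equation}\label{mllt}
\sup_{c\in\R}\sqrt n\,\Big|\esp\big[a\cdot b\circ T^n\cdot 1_{\{S_n\in c+I\}}\big]-\esp[a]\,\esp[b]\,|I|\,p_n(c)\Big|\longrightarrow0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-main}
These conclusions hold for every exponentially mixing smooth or SRB measure of
\begin{enumerate}
\item a surface diffeomorphism;
\item a partially hyperbolic diffeomorphism with one-dimensional centre;
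\item a partially hyperbolic diffeomorphism for which $\|DT^k|E^c\|$ grows at most polynomially.
\end{enumerate}
\end{corollary}

Among the examples are the time-one maps of geodesic flows in negative curvature and of mixing $C^\infty$ Anosov flows in dimension three \cite{Do98,Li,TZ}, and the ergodic automorphisms of tori and nilmanifolds \cite{GS}. For time-one maps the observable is arbitrary: it need not be an integral along the flow, as it is in \cite{DN}.

The proof starts from the identity $S_n\circ T-S_n=f\circ T^n-f$. When $m$ is a small multiple of $n$, exponential mixing makes the orbit segments of length $m$ at $x$ and at $T^nx$ independent, with an exponentially small error. So $(S_n\circ T^t)_{t<m}$ moves like a Birkhoff sum over $T\times T$. By invariance of $\mu$, the probability $\mu(S_n\in c+I)$ is the expected fraction of time that this sum spends in $c+I$. The local limit theorem thus becomes a statement about the regularity of a \emph{local time}.

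Local times can be studied by induction on scales, and there a qualitative form of independence is enough, because its errors are relative to the quantity being estimated. Pesin theory supplies this independence. It lets us gain a fixed factor at each scale, except at certain resonant frequencies, and we show that these are too far apart to matter.

Some ingredients come from elsewhere. The matching of unstable discs in Lemma \ref{match} is a version of the finite-time centre-stable holonomy of \cite{DKRH,Ma}. Lemma \ref{hj} adapts an idea of Hoffmann-J{\o}rgensen \cite{HJ}. Isolating resonant frequencies is familiar from local theorems for inhomogeneous sums \cite{DS}.

The theorem has two limitations. It gives no rate of convergence, since we assume no estimate on the measure of Pesin sets. We also do not know whether the extra condition in the presence of zero exponents can be dropped.

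Section \ref{s-not} describes the setting. Sections \ref{s-mom} and \ref{s-past} are preparatory, and end with the form of the central limit theorem that we need as an input. The passage to the local theorem is our main contribution. Resonances are studied in Section \ref{s-res} and local times in Section \ref{s-loc}, and Section \ref{s-proof} completes the proof. The geometric lemma is proved in the appendix.

\section{Notations}\label{s-not}

We give $M$ a Riemannian metric of diameter at most $1$ and take $0<\alpha\le1$. The symbols $\esp$, $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to the invariant probability measure $\mu$. We write $E^u$ and $E^{cs}$ for the sums of the Oseledets spaces with positive and non-positive exponents, and $\pi^u,\pi^{cs}$ for the associated projections.

\begin{assumption}\label{ass}\indent
\begin{itemize}
\item[(A1)] There are $l$, $C$ and $\eta>0$ such that $|\esp[u\cdot v\circ T^n]-\esp[u]\esp[v]|\le Ce^{-\eta n}\|u\|_{C^l}\|v\|_{C^l}$ for all smooth $u,v$ and all $n\ge0$.
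\item[(A2)] The measure $\mu$ is SRB: it has a positive exponent, and its conditional measures on unstable manifolds are absolutely continuous.
\item[(A3)] Either no exponent vanishes, or there are $\chi>0$ and $\theta<1$ such that, for almost every $x$ and all $0\le j\le k$,
\begin{equation}\label{A3}
\|DT^{k-j}\pi^{cs}(T^jx)\|\le C(x)e^{k^\theta},\qquad
\|DT^{j-k}\pi^{u}(T^kx)\|\le C(x)e^{k^\theta-\chi(k-j)} .
\end{equation}
\end{itemize}
\end{assumption}

For a smooth measure, (A1) gives a positive exponent \cite{DKRH}, and (A2) follows \cite{BP}. We may take $\theta\ge1/2$, and we set $\theta=1/2$ when no exponent vanishes. We fix
\[
\delta=(1-\theta)/5,\qquad \eps=\delta/100,\qquad B=10/\delta .
\]

Let $\beta\le1$ be a H\"older exponent of $f$, and let $\|u\|_{\rm H}$ be the sum of the supremum norm and the $\beta$-H\"older constant of $u$. We say that $u$ has \emph{resolution} $\rho$ if $\|u\|_{\rm H}\le e^\rho$. In that case $u\circ T^t$ has resolution $\rho+Ct$.

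For $0<\kappa<1$, choose a smooth partition of unity $(e_i)$ with $O(\kappa^{-\dim M})$ elements, whose supports have diameter at most $\kappa$ and bounded overlap, and whose derivatives of order $j$ are $O(\kappa^{-j})$. A function $u$ on $M\times M$ is within $C\kappa^\beta\|u\|_{\rm H}$ of a combination of the $e_i\otimes e_j$ with coefficients bounded by $\|u\|_\infty$. Apply (A1) to each term, with $\kappa$ exponentially small in $n$. After decreasing $\eta$ we obtain
\begin{equation}\label{W}
\Big|\int u(x,T^nx)\,d\mu(x)-\iint u\,d\mu\,d\mu\Big|\le Ce^{-\eta n}\|u\|_{\rm H}.
\end{equation}
The same approximation shows that $T\times T$ satisfies (A1). Hence $(T\times T,\mu\times\mu)$ satisfies Assumption \ref{ass}.

By (\ref{W}), $\esp[S_n^2]=n\sigma^2+O(1)$. If $\sigma=0$, the sums are bounded in $L^2$, so $f$ is an $L^2$ coboundary and is lattice. We assume $\sigma>0$ from Section \ref{s-past} on.

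The partition of unity also defines a Markov kernel
\[
\Pi_\kappa u=\sum_i e_i\,\frac{\esp[e_iu]}{\esp[e_i]},
\]
where the ratio means $\esp[u]$ if $\esp[e_i]=0$. The measure $\mu(dx)\Pi_\kappa(x,dy)$ is symmetric and is carried by pairs at distance at most $\kappa$. The map $x\mapsto\Pi_\kappa(x,\cdot)$ is $C/\kappa$-Lipschitz in total variation.

For functions on $\R$, we write $|g|_p$ for the $L^p$ norm, $\hat g(\xi)=\int g(s)e^{-i\xi s}ds$ and $g_q(s)=g(s/q)/q$. The support of $\hat g$ is the \emph{spectrum} of $g$. We fix a real even Schwartz function $\varphi$ with spectrum in $[-2,2]$ and $\hat\varphi=1$ on $[-1,1]$. Finally, we put
\[
V_\xi u=e^{i\xi f}\,u\circ T,\qquad \Phi(x,s)=(Tx,s+f(x)).
\]
The operator $V_\xi$ is unitary, and $\Phi$ preserves $\mu\times ds$. By ergodicity, $f$ is non-lattice exactly when no $V_\xi$ with $\xi\ne0$ has an eigenvector. A \emph{dyadic} integer is a power of $2$.

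\begin{example}
Let us check (A3) in the three cases of Corollary \ref{cor-main}. On a surface, an SRB measure has positive entropy \cite{LS}, so Ruelle's inequality for $T^{-1}$ gives a negative exponent. In case (iii), (\ref{A3}) is immediate. In case (ii), the function $\log\|DT|E^c\|$ is H\"older. If its mean is not zero, no exponent vanishes. If its mean is zero, then (\ref{mom}) below with $p=8$ and the Borel--Cantelli lemma give (\ref{A3}) with $\theta=2/3$.
\end{example}

\section{Moments of subadditive sequences}\label{s-mom}

\begin{lemma}\label{hj}
Let $p\ge2$ and $C_0>0$. There is $K$ such that, for all $m,N\ge1$ and every $Y\ge0$ of resolution $C_0m$,
\[
\Big\|\sum_{i<N}Y\circ T^{im}\Big\|_p\le KN^{1/p}\|Y\|_p+N^2\big(\|Y\|_{p/2}+1\big).
\]
\end{lemma}

\begin{proof}
Put $Y^{(i)}=Y\circ T^{im}$. By (\ref{W}), we can choose an integer $K$ such that $\esp[(Y^{(i)}Y^{(j)})^{p/2}]\le\|Y\|_{p/2}^p+1$ whenever $|i-j|\ge K$. Let $Z$ be the maximum of $\min(Y^{(i)},Y^{(j)})$ over these pairs, or $0$ if there are none. Then $\esp[Z^p]\le N^2(\|Y\|_{p/2}^p+1)$. Among any $K+1$ indices, two differ by at least $K$. So the sum is at most $K\max_iY^{(i)}+NZ$, and $\|\max_iY^{(i)}\|_p\le N^{1/p}\|Y\|_p$.
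\end{proof}

A sequence $Y_m\ge0$ is \emph{subadditive} if $Y_{m+m'}\le Y_m+Y_{m'}\circ T^m$.

\begin{corollary}\label{upgrade}
Let $(Y_m)$ be subadditive, and let $p\ge2$, $\gamma>1/p$ and $A\ge1$. Let $m_0\le m_1$ be dyadic, with $\|Y_{m_0}\|_p\le A$. Suppose that, for all dyadic $m\in[m_0,m_1]$, the function $Y_m$ has resolution $C_0m$ and $\|Y_m\|_{p/2}\le A(m/m_0)^\gamma$. Then $\|Y_m\|_p\le CA(m/m_0)^\gamma$ for these $m$, with $C$ independent of $A$, $m_0$ and $m_1$.
\end{corollary}

\begin{proof}
Choose a dyadic $N$ with $KN^{1/p}\le N^\gamma/2$. The ratios $y_m=\|Y_m\|_p/(A(m/m_0)^\gamma)$ satisfy $y_m\le N$ for $m\le Nm_0$, and $y_{Nm}\le y_m/2+2N^2$.
\end{proof}

Applying this repeatedly to $|S_m|$ gives $\|S_m\|_p\le C_p\sqrt m$ for all $p$ and all dyadic $m$. Put $S_n^*=\max_{t\le n}|S_t|$. Expanding $t$ in base $2$ gives $\|S^*_{2^j}\|_p\le\sum_{i\le j}2^{(j-i)/p}\|S_{2^i}\|_p$. Taking $p>2$, we conclude that
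\begin{equation}\label{mom}
\|S_n^*\|_p\le C_p\sqrt n\qquad\text{for all }n\ge1\text{ and }p<\infty .
\end{equation}

\section{Separating the past from the future}\label{s-past}

Let $\PP(\rho)$ be the set of Borel functions $F:M\to\C$ with $|F|\le1$ and
\[
|F(x)-F(y)|\le e^\rho\sup_{k\ge0}d(T^{-k}x,T^{-k}y)^\beta .
\]
Define $\FF(n,\rho)$ in the same way, using $d_n(x,y)=\max_{0\le k\le n}d(T^kx,T^ky)$ in place of the supremum over the past. A function bounded by $1$ and of resolution $\rho$ belongs to both sets. In this section and in the appendix, $n$ and $\rho$ tend to infinity in such a way that
\begin{equation}\label{range}
n^\theta/\rho\to0,\qquad \rho/n\to0 .
\end{equation}
All $o(1)$ terms are uniform over the functions considered.

We use the following facts from Pesin theory \cite{BP}. For almost every $x$, the unstable manifold $W^u(x)$ is an injectively immersed $C^1$ manifold tangent to $E^u(x)$. If no exponent vanishes and $2\chi$ is the smallest modulus of an exponent, then almost surely
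\begin{equation}\label{hyp}
\|DT^{j}\pi^{cs}(T^kx)\|+\|DT^{-j}\pi^{u}(T^kx)\|\le C(x)e^{\alpha\chi k/400}e^{-\chi j}\qquad(j,k\ge0).
\end{equation}
There are compact \emph{Pesin sets} $\Lambda$, of measure arbitrarily close to $1$, with the following properties. On $\Lambda$, the splitting is continuous and the function $C(x)$ in (\ref{A3}) or (\ref{hyp}) is bounded. The local unstable manifolds of points of $\Lambda$ have uniform size and vary continuously in the $C^1$ topology. Finally, $d(T^{-k}x,T^{-k}y)\le Cd(x,y)$ for $x\in\Lambda$, $y\in W^u_{\rm loc}(x)$ and $k\ge0$.

Put $\tau=e^{-8\rho/\beta}$, and let $\A(x,\cdot)$ be the normalized volume on the ball of radius $\tau$ about $x$ in $W^u(x)$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{match}
Fix a Pesin set $\Lambda$, and let $x,x'\in\Lambda$ with $d(x,x')=o(\tau)$. There is a measure on $M\times M$, of mass at least $\A(x,\Lambda)-o(1)$, whose marginals are dominated by $\A(x,\cdot)$ and $\A(x',\cdot)$, and which is carried by pairs $(z,y)$ with $d(z,y)=o(\tau)$ and $d_n(z,y)\le\tau^{1/4}$. The estimates are uniform in $x$ and $x'$.
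\end{lemma}

\begin{proposition}\label{markov}
There are Markov kernels $\MM$ and $\NN$ on $M$, depending on $n$ and $\rho$, with the following properties.
\begin{enumerate}
\item Both are $e^{C\rho}$-Lipschitz in total variation.
\item $\mu(dx)\MM(x,dy)-\mu(dy)\NN(y,dx)\to0$ in total variation.
\item If $G$ is Borel, $G(\cdot,y)\in\PP(\rho)$ for all $y$, and $G(x,\cdot)\in\FF(n,\rho)$ for all $x$, then
\[
\int G(x,x)\,d\mu(x)=\iint G(x,y)\,\MM(x,dy)\,d\mu(x)+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first claim that
\begin{equation}\label{sym}
\mu(dx)\A(x,dy)-\mu(dy)\A(y,dx)\to0\quad\text{in total variation.}
\end{equation}
By (A2) and dominated convergence, it is enough to check this when $\mu$ is replaced by an integrable density on one leaf. By approximation in $L^1$, we may take this density continuous and compactly supported. The claim then holds because the volume of a small ball is locally uniformly asymptotic to its Euclidean value.

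In particular, $\int\A(x,\Lambda^c)\,d\mu\to\mu(\Lambda^c)$. Let $(x,x')$ have law $\mu(dx)\Pi_\kappa(x,dx')$, with $\kappa=o(\tau)$. The mass left unmatched by Lemma \ref{match} is then on average at most $3\mu(\Lambda^c)+o(1)$, and $\mu(\Lambda^c)$ is arbitrarily small. Taking $\kappa=\tau^2$, we find that for each fixed $\iota>0$
\[
\int\big\|\Pi_{\tau^2}\A\Pi_{\iota\tau}(x,\cdot)-\A\Pi_{\iota\tau}(x,\cdot)\big\|_{TV}\,d\mu(x)\to0 .
\]
This remains true if $\iota\to0$ slowly enough, and we may require $\iota\ge\tau$. For such an $\iota$, put $\MM=\Pi_{\iota\tau}\A$ and $\NN=\Pi_{\tau^2}\A\Pi_{\iota\tau}$. Then (i) is clear. Property (ii) follows from the last display, (\ref{sym}) and the symmetry of $\Pi_{\iota\tau}$.

By (\ref{sym}), the left side of (iii) equals $\iint G(y,y)\A(x,dy)\,d\mu(x)+o(1)$. If $x\in\Lambda$, the past orbits of $x$ and $y$ stay $C\tau$-close, so we may replace $G(y,y)$ by $G(x,y)$. Now use the matching with $\kappa=\iota\tau$. On matched pairs, $G(x,\cdot)$ varies by at most $e^\rho\tau^{\beta/4}=e^{-\rho}$. So we may replace $\A$ by $\Pi_{\iota\tau}\A$.
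\end{proof}

By (ii), both kernels preserve $\mu$ up to $o(1)$ in total variation.

\begin{corollary}\label{three}
Let $G(x,s,y)$ be a Borel function on $M\times\R\times M$ which belongs to $\PP(\rho)$ in $x$, belongs to $\FF(n,\rho)$ in $y$, and is $e^\rho$-Lipschitz in $s$. Then, for $0\le t\le n$,
\[
\int G(x,S_t(x),T^tx)\,d\mu=\iiint G(x',S_t(x),y')\,\NN(x,dx')\,\MM(T^tx,dy')\,d\mu(x)+o(1),
\]
where $\MM$ and $\NN$ are given by Proposition \ref{markov} for suitable constant multiples of $\rho$.
\end{corollary}

\begin{proof}
Apply (iii), with $2\rho$, to $(x,y)\mapsto G(T^{-t}x,S_t(T^{-t}x),y)$. This replaces $G$ by $G'(x,s,y)=\int G(x,s,y')\MM(y,dy')$. Then apply (iii) and (ii), with a larger multiple of $\rho$, to $(x,y)\mapsto G'(x,S_t(y),T^ty)$.
\end{proof}

\begin{corollary}\label{clt}
Let $a,b$ be bounded by $1$ and of resolution $\rho$, and let $\zeta\in\R$ remain bounded. Then
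\[
\esp\big[a\cdot e^{i\zeta S_n/\sqrt n}\cdot b\circ T^n\big]=\esp[a]\,\esp[b]\,e^{-\sigma^2\zeta^2/2}+o(1).
\]
\end{corollary}

\begin{proof}
Choose $t$ with $\rho/t\to0$ and $t/n\to0$. For $F\in\PP(2\rho)$ and $G\in\FF(n,2\rho)$, Corollary \ref{three} and (\ref{W}) give
\[
\esp[F\cdot G\circ T^t]=\esp[\NN F\cdot(\MM G)\circ T^t]+o(1)=\esp[F]\,\esp[G]+o(1).
\]
Fix $k$. Place $k$ blocks of length $\ell\sim n/k$ in $[0,n]$, separated from each other and from the endpoints by gaps of length $t+O(k)$. The gaps contribute $o(\sqrt n)$ to $S_n$ in $L^2$. So our expectation equals $\esp[a]\,\esp[b]\,\esp[e^{i\zeta S_\ell/\sqrt n}]^k+o(1)$. By (\ref{mom}),
\[
\esp[e^{i\zeta S_\ell/\sqrt n}]=1-\frac{\sigma^2\zeta^2}{2k}+O(k^{-3/2})+o(1).
\]
It remains to let $k\to\infty$.
\end{proof}

\section{Resonant frequencies}\label{s-res}

Let $\RR(m)$ be the set of $\xi\in\R$ for which there are functions $a,b$, bounded by $1$ and of resolution $m^{1-3\delta}$, with
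\[
|\langle V_\xi^mb,a\rangle|>0.99 .
\]
We call these frequencies \emph{resonant} at time $m$. The set $\RR(m)$ is symmetric and contains $0$. We do not try to exclude other resonances. We show instead that they form small, well separated clusters.

\begin{lemma}\label{sep}
There is an integer $H\ge1$ such that, for large $m$, any $\xi,\xi'\in\RR(m)$ satisfy
\[
|\xi-\xi'|\le Hm^{-1/2}\qquad\text{or}\qquad|\xi-\xi'|>m^{-1/2+\delta}.
\]
\end{lemma}

\begin{proof}
If $|Z|\le1$ and $\esp[Z]>0.99$, then $\|1-Z\|_2^2\le0.02$. After a rotation, this applies to $Z=\bar aV_\xi^mb$ and to the corresponding function $Z'$ for $\xi'$. Hence $|\esp[Z\overline{Z'}]|\ge1/2$. Put $\zeta=\xi-\xi'$ and $V=V_\zeta$. We have found new functions $a,b$, bounded by $1$ and of resolution $\rho=2m^{1-3\delta}$, with $|\langle V^mb,a\rangle|\ge1/2$.

Suppose that $Hm^{-1/2}<|\zeta|\le m^{-1/2+\delta}$. Put $t=\lceil10/(\sigma\zeta)^2\rceil$, so that
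\[
10\sigma^{-2}m^{1-2\delta}\le t\le10m/(\sigma H)^2+1 .
\]
For $1\le j\le9$, the pair $(jt,\rho)$ satisfies (\ref{range}). So Corollary \ref{clt} gives $|\langle V^{jt}b,b\rangle|\le e^{-5}+o(1)$. Define
\[
\Omega(x,y)=\frac1{10}\sum_{j=0}^9\overline{V^{jt}a}(x)\,V^{jt}b(y).
\]
Expanding the square, we get $\iint|\Omega|^2d\mu\,d\mu\le\frac1{10}+e^{-5}+o(1)$.

On the other hand, $V$ is unitary, so $\langle V^mb,a\rangle=\int e^{i\zeta S_m(x)}\Omega(x,T^mx)\,d\mu$. Therefore $\int|\Omega(x,T^mx)|^2d\mu\ge1/4$. The function $|\Omega|^2$ has resolution $Ct$, which is less than $\eta m/2$ if $H$ is large. This contradicts (\ref{W}).
\end{proof}

From now on, frequencies range over an arbitrary fixed bounded set. We put $r(m)=m^{1-4\delta}$ and $c_0=10^{-6}$.

\begin{lemma}\label{decay}
Fix $N$ and $C_0$. As $m\to\infty$,
\[
\big|\esp[F\cdot V_\xi^tG]\big|\le2e^{-c_0t/m}+o(1),
\]
uniformly in $\xi\notin\RR(m)$, $0\le t\le Nm$, $F\in\PP(C_0r(m))$ and $G\in\FF(Nm,C_0r(m))$.
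\end{lemma}

\begin{proof}
Write $V=V_\xi$. If $a,b$ are bounded by $1$ and have resolution $O(r(m))$, then for large $m$
\begin{equation}\label{contr}
|\langle V^mb,a\rangle|\le(1-c_0)\|a\|_2\|b\|_2+1/m .
\end{equation}
Indeed, if this fails, both norms exceed $1/m$. We normalize them to be $1$, which keeps the resolution $O(r(m))$. By (\ref{W}), $\|a\|_1\|b\|_1\ge1-2c_0$. So $|a|$ and $|b|$ are within $2\sqrt{c_0}$ of $1$ in $L^2$. Since $1-c_0-4\sqrt{c_0}>0.99$, the functions $a/\max(1,|a|)$ and $b/\max(1,|b|)$ show that $\xi\in\RR(m)$, a contradiction.

Now define $b_0=\MM_0G$ and $b_{i+1}=\MM_{i+1}V^mb_i$ for $i<\lfloor t/m\rfloor$. Here $\MM_i,\NN_i$ come from Proposition \ref{markov} with $n=Nm$ and $\rho=K_ir(m)$, where the constants $K_i$ are chosen successively large enough. For any $u$ and $t'\le Nm$, we have $\esp[F\,V^{t'}u]=\esp[F'u]$ with $F'=(Fe^{i\xi S_{t'}})\circ T^{-t'}\in\PP(2C_0r(m))$. So Proposition \ref{markov}(iii) gives, by induction,
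\[
\esp[F\,V^tG]=\esp[F\,V^{t-im}b_i]+o(1).
\]
By Proposition \ref{markov}(ii), Jensen's inequality and (\ref{contr}),
\[
\|b_{i+1}\|_2^2=\langle V^mb_i,\NN_{i+1}b_{i+1}\rangle+o(1)\le(1-c_0)\|b_i\|_2\|b_{i+1}\|_2+o(1).
\]
There are at most $N$ steps, so $\|b_i\|_2\le(1-c_0)^i+o(1)$. Take $i=\lfloor t/m\rfloor$.
\end{proof}

We call a function $w$ \emph{$q$-tame} if $|w|\le q^B$ and $|w(x)-w(y)|\le q^Bd_{q^2}(x,y)^\beta$. Any H\"older function is $q$-tame for large $q$. Given $w$, put
\[
v_m(\xi)=\Big\|\frac1m\sum_{t<m}V_\xi^tw\Big\|_2^2+\frac1m .
\]
By the triangle inequality, $v_{2m}\le v_m$.

\begin{lemma}\label{gain}
Let $N$ be a sufficiently large dyadic integer. For all large $m$, all $q\le\sqrt m$ and all $q$-tame $w$,
\[
v_{Nm}(\xi)\le N^{\eps-1}v_m(\xi)\qquad\text{if }\xi\notin\RR(m).
\]
\end{lemma}

\begin{proof}
Write $V=V_\xi$ and $g=v_m(\xi)^{-1/2}m^{-1}\sum_{t<m}V^tw$. Then $\|g\|_2\le1$. The supremum of $g$ and its H\"older constant for $d_{2m}$ are bounded by a power of $m$. Let $g'=g/\max(1,|g|/N^2)$, so that $\|g-g'\|_1\le N^{-2}$. Apply (\ref{W}) to the moduli of $g$, $g'$ and $g-g'$. For $i$ larger than a constant independent of $N$, this gives
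\[
|\langle V^{im}g,g\rangle-\langle V^{im}g',g'\rangle|\le2N^{-2}+o(1).
\]
Lemma \ref{decay} applies to $F=N^{-2}\overline{V^{-2m}g'}$ and $G=N^{-2}g'$. It gives $|\langle V^{im}g',g'\rangle|\le2N^4e^{-c_0(i-2)}+o(1)$ for $2\le i<N$. Hence $|\langle V^{im}g,g\rangle|\le1/N$ for $C\log N\le i<N$, and
\[
\Big\|\frac1N\sum_{i<N}V^{im}g\Big\|_2^2\le\frac{C\log N}N .
\]
Since $1/(Nm)\le v_m/N$, the lemma follows.
\end{proof}

Fix a power of $4$, denoted $N_0$, to which Lemma \ref{gain} applies and for which $H+1+N_0^\eps\le N_0^{2\eps}$. Put
\[
m_j=N_0^j,\qquad \bar v_j=\max_{0\le i\le j}N_0^{(\eps-1)(j-i)}v_{m_i},\qquad u_j=\bar v_j^{\,(1-\eps)/2}.
\]
Since $\bar v_{j+1}=\max(v_{m_{j+1}},N_0^{\eps-1}\bar v_j)$, for a fixed H\"older function $w$ and large $j$ we have
\begin{equation}\label{uj}
N_0^{-1/2}u_j\le u_{j+1}\le u_j,\qquad u_{j+1}\le N_0^{\eps-1/2}u_j\ \text{ outside }\RR(m_j).
\end{equation}

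\begin{lemma}\label{tree}
Let $w$ be H\"older, and let $J\subset\R$ be a compact set on which $v_{m_j}\to0$ pointwise.
\begin{enumerate}
\item Every $m_j^{-1/2}$-separated set $\XX\subset J$ satisfies $\sum_{\xi\in\XX}u_j(\xi)\le Cm_j^{2\eps}$.
\item Let $\Sigma_j$ be the supremum of $\sum_{\xi\in\XX}u_j(\xi)$ over the $m_j^{(\delta-1)/2}$-separated sets $\XX\subset J$. Then $\Sigma_j\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Theta_j$ be the supremum of $\sum_\XX u_{j+1}$ over the $m_j^{-1/2}$-separated sets $\XX\subset J$, and let $j$ be large. By Lemma \ref{sep}, $\XX\cap\RR(m_j)$ splits into $H+1$ sets which are $m_{j-1}^{-1/2}$-separated. The rest of $\XX$ splits into $\sqrt{N_0}$ such sets. So (\ref{uj}) gives $\Theta_j\le(H+1+N_0^\eps)\Theta_{j-1}\le N_0^{2\eps}\Theta_{j-1}$. As $u_j\le\sqrt{N_0}\,u_{j+1}$, this proves (i).

(ii) Let $j$ be large, $h=\lfloor\delta j/2\rfloor$, and let $\XX$ be $m_j^{(\delta-1)/2}$-separated. Distinct points of $\XX$ are then more than $Hm_{j-h}^{-1/2}$ apart. Call $\xi\in\XX$ \emph{strong} if $\xi\in\RR(m_i)$ for more than half of the indices $i\in[j-h,j)$. By (\ref{uj}) and (i), the other points contribute at most
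\[
N_0^{(\eps-1/2)h/2}\cdot Cm_{j-h}^{2\eps}\le Cm_j^{-\delta/20}.
\]
Any two strong points lie in a common $\RR(m_i)$ with $j-h\le i<j$. By Lemma \ref{sep}, the strong points are therefore $m_{j-1}^{(\delta-1)/2}$-separated.

Repeat this selection on the strong points at level $j-1$, and continue down to a fixed large level $k$. The number of points left is bounded by a constant $D_k$. Since $u_j\le u_i$ for $i\le j$,
\[
\Sigma_j\le D_k\sup_Ju_j+C\sum_{i>k}m_i^{-\delta/20}.
\]
By Dini's theorem, $\sup_Ju_j\to0$. Let $j\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Local times}\label{s-loc}

A \emph{packet} of scale $q$ is a function $h(s)=e^{i\xi_0s}g_q(s)$, where $\xi_0$ is bounded and $g$ belongs to a fixed bounded set of Schwartz functions with spectrum in $[-3/4,3/4]$. Its \emph{band} is the interval $[\xi_0-1/q,\xi_0+1/q]$. Given a packet $h$ and a $q$-tame function $w$, define
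\begin{gather*}
L_m=\sum_{t<m}(w\otimes h)\circ\Phi^t,\\
X_m(x)=|L_m(x,\cdot)|_2,\qquad Y_m(x)=|L_m(x,\cdot)|_4,\qquad Z_m(x)=|L_m(x,\cdot)|_\infty .
\end{gather*}
These three sequences are subadditive. For $m\ge q^2$, the map $x\mapsto L_m(x,\cdot)$, with values in $L^2$, $L^4$ or $L^\infty$, has supremum and $d_{2m}$-H\"older constant bounded by a power of $m$. In particular $X_m$, $Y_m$ and $Z_m$ have resolution $Cm$. The Fourier transform of $L_m$ in $s$ is
\begin{equation}\label{FT}
\hat L_m(\cdot,\xi)=\hat h(\xi)\sum_{t<m}V_\xi^tw .
\end{equation}

A local time has size $\sqrt m$. The next proposition shows that its part in a non-resonant band is smaller by a power, uniformly in space.

\begin{proposition}\label{local}
Let $p\in\{8,16\}$, and let $q,Q$ be dyadic with $2q\le Q\le q^{1+\delta}$. Suppose that $\|X_{q^2}\|_p\le Aq^{3/2}$, where $A\ge1/q$. Suppose also that the band of $h$ is disjoint from $\RR(m)$ for all dyadic $m$ with $32H^2q^2\le m<Q^2$. Then
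\[
\|Z_{Q^2/2}\|_p\le CA\,Q\,(q/Q)^{1/5},
\]
with $C$ independent of $q,Q,A,w$ and $h$.
\end{proposition}

\begin{proof}
Below, $m$ is dyadic and $q^2\le m<Q^2$. Put $E_m=Aq^{5/4}(m/q^2)^{2/5}\ge1$. By (\ref{FT}) and Bernstein's inequalities, $Y_m\le Cq^{-1/4}X_m$ and $Z_m\le Cq^{-1/4}Y_m$. So it is enough to prove that
\begin{equation}\label{goal}
\|Y_m\|_p\le CE_m .
\end{equation}
Subadditivity gives this when $m/q^2$ is bounded. We may therefore assume that $q$ is large.

\medskip
\emph{Step 1: the $L^2$ norm.} Plancherel's formula gives $\int|\hat h|^2v_{q^2}\le C(q^{-4}\|X_{q^2}\|_2^2+q^{-3})\le CA^2/q$. By Lemma \ref{gain},
\[
\|X_m\|_2^2\le Cm^2\int|\hat h|^2v_m\le CA^2q^3(m/q^2)^{21/20}.
\]
By Corollary \ref{upgrade}, $\|X_m\|_4^2$ obeys the same bound. Hence
\begin{equation}\label{X4}
m^{-1/2}\|X_m\|_4^4\le CE_m^4 .
\end{equation}

\emph{Step 2: the gain at one scale.} We claim that, for every large dyadic $N$, if $q$ is large in terms of $N$ and $m\ge32H^2q^2$, then
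\begin{equation}\label{key}
\|Y_{Nm}\|_4\le N^{1/3}\|Y_m\|_8+C_NE_m .
\end{equation}
In this step, $C$ does not depend on $N$. Put $y=\|Y_m\|_8+E_m$. Expand $\|Y_{Nm}\|_4^4=\iint|L_{Nm}|^4ds\,d\mu$ using $L_{Nm}=\sum_{i<N}L_m\circ\Phi^{im}$. Each of the $N^4$ terms has modulus at most $y^4$. Order its indices as $i_1\le\dots\le i_4$, and let $k=\lceil(32/c_0)\log N\rceil$. At most $CN\log^3N$ terms have all three gaps smaller than $k+2$.

Consider a term with $i_{j+1}-i_j\ge k+2$ for some $j$. Let $F$ be the product of its first $j$ factors, composed with $\Phi^{-(i_j+2)m}$. Let $G$ be the product of the other factors, composed with $\Phi^{-i_{j+1}m}$. The term equals
\[
\iint F\cdot G\circ\Phi^t\,ds\,d\mu,\qquad t=(i_{j+1}-i_j-2)m\in[km,Nm].
\]
We view $F$ and $G$ as functions on $M$ with values in the dual spaces $L^{4/j}(\R)$ and $L^{4/(4-j)}(\R)$. The first is H\"older with respect to the past orbit and the second with respect to $d_{(N+2)m}$, with constants polynomial in $m$.

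We first replace $G$ by $G*\psi$, where the convolution is in $s$ and
\begin{equation}\label{psi}
|\psi|_1+|\psi'|_1\le C,\qquad\hat\psi\text{ has bounded support and vanishes on }\RR(m).
\end{equation}
If $j=1$ or $j=3$, one of $F,G$ is a single factor. The term then depends only on the values of $\hat G$ within $3/(4q)$ of $\xi_0$, or of $-\xi_0$. Take for $\hat\psi$ a smooth cutoff equal to $1$ there and supported in the band, or in its reflection. The term does not change.

If $j=2$, the spectrum of $G$ lies within $2/q$ of a point $\xi_1\in\{0,\pm2\xi_0\}$. Let $\xi_2$ be a point of $\RR(m)$ within $4/q$ of $\xi_1$, or $\xi_2=\xi_1$ if there is none. Take
\[
\hat\psi(\xi)=\hat\varphi\big(q(\xi-\xi_1)/2\big)\Big(1-\hat\varphi\big(\sqrt m(\xi-\xi_2)/H\big)\Big).
\]
As $8/q\le m^{-1/2+\delta}$, Lemma \ref{sep} gives (\ref{psi}). The difference $G-G*\psi$ is the convolution of $G$ with a function bounded by $C/\sqrt m$. The $L^1(\R)$ norm of a product of two factors is at most the product of their $L^2(\R)$ norms. So the term changes by at most $Cm^{-1/2}\|X_m\|_4^4$, which is at most $CE_m^4$ by (\ref{X4}).

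Next we truncate. Put
\[
F_1=\frac F{\max\big((Ny)^j,|F|_{4/j}\big)},\qquad G_1=\frac G{\max\big((Ny)^{4-j},|G|_{4/(4-j)}\big)} .
\]
The event that one of the four functions $Y_m\circ T^{i_lm}$ exceeds $Ny$ has probability at most $4N^{-8}$. By the Cauchy--Schwarz inequality, the modified term is within $CN^{-4}y^4$ of $(Ny)^4\Gamma$, where
\[
\Gamma=\iint F_1\cdot(G_1*\psi)\circ\Phi^t\,ds\,d\mu .
\]

We now estimate $\Gamma$. Apply Corollary \ref{three}, with $\rho=r(m)$, to a constant multiple of
\[
(x,s',x')\mapsto\int F_1(x,s)\,(G_1*\psi)(x',s+s')\,ds .
\]
At a cost of $o(1)$, it replaces $F_1,G_1$ by $F_2=\NN F_1$ and $G_2=\MM G_1$. These take values in the unit balls and are $e^{Cr(m)}$-Lipschitz on $M$. With the same $C$, let $\kappa=e^{-2Cr(m)}$. Let $\Pi$ be the operator obtained from $\Pi_\kappa$ by dropping the terms with $\esp[e_i]<\kappa^{\dim M+1}$. The total mass dropped is $O(\kappa)$, so we may replace $F_2,G_2$ by $\Pi F_2,\Pi G_2$ at a further cost of $o(1)$. Since $\Pi$ is symmetric, $|\Gamma|$ is at most $o(1)$ plus the norm on $L^{4/(4-j)}(\mu\times ds)$ of the operator
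\[
\mathcal K:\ u\longmapsto\Pi\big[(\Pi u*\psi)\circ\Phi^t\big].
\]

On $L^1$ and $L^\infty$, the norm of $\mathcal K$ is at most $|\psi|_1\le C$. On $L^2$, by Plancherel's formula, it is at most $C\sup\|\Pi V_\xi^t\Pi\|_{2\to2}$, where the supremum is over the $\xi$ with $\hat\psi(\xi)\neq0$. For the retained indices, (\ref{W}) gives $\esp[e_i\cdot e_{i'}\circ T^t]\le2\esp[e_i]\esp[e_{i'}]$. Together with Lemma \ref{decay}, this shows that
\[
\|\Pi V_\xi^t\Pi\|_{1\to\infty}\le2,\qquad\|\Pi V_\xi^t\Pi\|_{\infty\to1}\le2e^{-c_0k}+o(1).
\]
By the Riesz--Thorin theorem, $\|\mathcal K\|_{2\to2}\le Ce^{-c_0k/2}+o(1)$. Interpolating again, $\mathcal K$ has norm at most $Ce^{-c_0k/4}+o(1)$ on $L^{4/3}$, $L^2$ and $L^4$. So $|\Gamma|\le CN^{-8}$ for large $q$.

Adding all the terms, we get $\|Y_{Nm}\|_4^4\le CN(\log N)^3y^4+CN^4E_m^4$. This proves (\ref{key}).

\medskip
\emph{Step 3: iteration.} Put $y_m=\|Y_m\|_8/E_m$. Lemma \ref{hj} for $Y_{Nm}$, followed by (\ref{key}), gives for dyadic $N'$
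\[
y_{N'Nm}\le K(N')^{1/8-2/5}\,y_{Nm}+(N')^2N^{1/3-2/5}\,y_m+C_{N,N'} .
\]
Choose first $N'$ and then $N$ so that both coefficients are at most $1/4$. By induction $y_m$ is bounded, which is (\ref{goal}) for $p=8$. The case $p=16$ follows from Corollary \ref{upgrade}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s-proof}

We apply Sections \ref{s-res} and \ref{s-loc} to the map $\tilde T=T\times T$, the measure $\mu\times\mu$ and the observable
\[
\tilde f(x,y)=f(y)-f(x),
\]
whose asymptotic variance is $2\sigma^2$. Its Birkhoff sums are denoted $\tilde S_t$. Until the end of the proof, $\Phi$, $\RR(m)$, $v_m$, $L_m$, tameness and the norms $\|\cdot\|_p$ refer to this system. The symbols $S_n$ and $V_\xi$ keep their original meaning.

Let $\nu_{n,c}$ be $\sqrt n$ times the law of $(x,T^nx,S_n(x)-c)$ under $\mu$. Replacing $x$ by $Tx$ transforms this triple by $\Phi$. So $\nu_{n,c}$ is $\Phi$-invariant, and
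\begin{equation}\label{inv}
\nu_{n,c}(w\otimes h)=\nu_{n,c}(L_m)/m\qquad\text{for every }m .
\end{equation}

Let $q_n$ be the largest dyadic integer not exceeding $c_1\sqrt n$. We choose $c_1>0$ so small that $q_n$-tame functions, and the functions $Z_m$ with $q^2\le m\le q_n^2$, have resolution $\eta n/2$. Let $\WW(q)$ be the set of $q$-tame functions with $\|w\|_8\le1$. These sets increase with $q$. For dyadic $q\le q_n$, put
\[
U_n(q)=\sup\big\{|\nu_{n,c}(w\otimes\varphi_q)|:\ c\in\R,\ w\in\WW(q)\big\}<\infty .
\]
Choose a Schwartz function $\vartheta\ge1_{[-1,1]}$ with spectrum in $[-1,1]$. Then $\vartheta_q=\vartheta_q*\varphi_q$. Summing over translates of $\vartheta_q$, we get
\begin{equation}\label{pos}
\nu_{n,c}\big(w\otimes q^{-1}(1+|s|/q)^{-2}\big)\le CU_n(q)\qquad\text{if }w\in\WW(q),\ w\ge0 .
\end{equation}

We shall dominate the local time of a packet by a positive function living at a larger scale. Let $h$ be a packet of scale $q$, let $w$ be $q$-tame, let $Q\ge2q$ be dyadic and $m=Q^2/2$. Put
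\[
w^*(z)=\sup_s\ Q(1+|s|/Q)^2\,|L_m(z,s)|/m .
\]
By (\ref{inv}) and (\ref{pos}), for any $D>0$,
\begin{equation}\label{dom}
|\nu_{n,c}(w\otimes h)|\le CD\,U_n(Q)\qquad\text{if }w^*/D\in\WW(Q)\text{ and }Q\le q_n .
\end{equation}
We need two properties of $w^*$. First, $(1+|s|/Q)^2(|h|+|h'|)(s+s')\le CQ^2$ for $|s'|\le Cm$. So if $K_w$ bounds both $w$ and its H\"older constant for $d_{q^2}$, then
\begin{equation}\label{tame}
CQ^5K_w\ \text{ bounds both $w^*$ and its H\"older constant for }d_{Q^2}.
\end{equation}
Second, for all $\lambda\ge1$ and $l\ge0$,
\begin{equation}\label{star}
w^*\le C\Big(\lambda+\frac{\tilde S_m^*}Q\Big)^2\frac{Z_m}Q+C_l\,\lambda^{-l}\,\frac qQ\cdot\frac1m\sum_{t<m}|w|\circ\tilde T^t .
\end{equation}
The first term accounts for $|s|\le\lambda Q+2\tilde S_m^*$. For the other values of $s$ we use $|h(s+\tilde S_t)|\le C_l\,q^{-1}(q/|s|)^{l+2}$.

\begin{lemma}[Low frequencies]\label{low}
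There are $q_0$ and $C$ such that $U_n(q)\le C$ for all dyadic $q\in[q_0,q_n]$. Moreover, if $a,b$ are H\"older and bounded by $1$, then for large dyadic $q$
\begin{equation}\label{meso}
\limsup_{n\to\infty}\ \sup_c\big|\nu_{n,c}(a\otimes b\otimes\varphi_q)-\esp[a]\,\esp[b]\,\sqrt n\,p_n(c)\big|\le Cq^{-\delta/10}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q<q_n$ be large and $w\in\WW(q)$. The function $\varphi_q-\varphi_{2q}$ is a sum of two packets $h$, with bands $\pm[1/(4q),9/(4q)]$. Since $0\in\RR(m)$, Lemma \ref{sep} shows that these bands avoid $\RR(m)$ for $32H^2q^2\le m\le q^{2+2\delta}$. Also $\|X_{q^2}\|_8\le q^2|h|_2\le Cq^{3/2}$. So Proposition \ref{local} applies with $p=8$ and $A=C$. Let $Q$ be the largest dyadic integer not exceeding $q^{1+\delta}$.

Suppose that $Q\le q_n$. By (\ref{mom}), the probability that $\tilde S_m^*>q^{\delta/20}Q$ decays faster than any power of $q$. On this event we use (\ref{tame}), and off it we use (\ref{star}) with $\lambda=1$. We obtain $\|w^*\|_8\le Cq^{-\delta/10}$. The choice of $B$ gives $Q^5q^{B+1}\le Q^B$ for large $q$. So (\ref{tame}) shows that (\ref{dom}) applies with $D=Cq^{-\delta/10}$.

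If $Q>q_n$, we apply Proposition \ref{local} with $q_n$ in place of $Q$. With $m=q_n^2/2$, (\ref{inv}) and (\ref{W}) give
\[
|\nu_{n,c}(w\otimes h)|\le\frac{\sqrt n}m\int Z_m(x,T^nx)\,d\mu\le C(q/q_n)^{1/5}.
\]
In both cases,
\begin{equation}\label{band}
\big|\nu_{n,c}\big(w\otimes(\varphi_q-\varphi_{2q})\big)\big|\le Cq^{-\delta/10}\max_{q\le q'\le q_n}U_n(q')+C(q/q_n)^{1/5}.
\end{equation}
By (\ref{W}) we also have $U_n(q_n)\le C$. Let $U=\max_{q_0\le q\le q_n}U_n(q)$. Summing (\ref{band}) over dyadic scales gives $U\le C+Cq_0^{-\delta/10}U$. For $q_0$ large, this proves the first assertion.

Now take $w=a\otimes b$, which lies in $\WW(q)$ for large $q$. Fix $k$ and put $q'=2^{-k}q_n$. By (\ref{band}), replacing $\varphi_q$ by $\varphi_{q'}$ in (\ref{meso}) costs at most $Cq^{-\delta/10}+C2^{-k/5}$. The functions $\sqrt n\,\varphi_{q'}(\sqrt n\,\cdot-c)$ are bounded and Lipschitz, uniformly in $n$ and $c$. So Corollary \ref{clt} gives, uniformly in $c$,
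\begin{align*}
\nu_{n,c}(w\otimes\varphi_{q'})&=\esp[a]\,\esp[b]\,\sqrt n\,(p_n*\varphi_{q'})(c)+o(1)\\
&=\esp[a]\,\esp[b]\,\sqrt n\,p_n(c)+O(2^{-k})+o(1).
\end{align*}
Letting $k\to\infty$ proves (\ref{meso}).
\end{proof}

\begin{lemma}[Nonzero frequencies]\label{high}
Suppose that $f$ is non-lattice. Let $a,b$ be H\"older and bounded by $1$, and let $\hat g\in C_c^\infty(\R\setminus\{0\})$. Then $\sup_c|\nu_{n,c}(a\otimes b\otimes g)|\to0$.
\end{lemma}

\begin{proof}
Let $w=a\otimes b$, and let $J\subset\R\setminus\{0\}$ be a compact neighbourhood of the spectrum of $g$. For $\xi\in J$,
\[
v_m(\xi)\le\frac1m+\frac2m\sum_{t<m}|\langle V_\xi^tb,b\rangle| .
\]
This tends to $0$ by Wiener's theorem, because $V_\xi$ has no eigenvector. So Lemma \ref{tree} applies.

Take $j$ large and $q=m_j^{1/2}$. A smooth partition of unity in frequency writes $g=\sum_kh^k$, where $h^k$ is a packet of scale $q$ with band $J_k=[(k-1)/q,(k+1)/q]\subset J$. Put $A_k=\sup_{J_k}\bar v_j^{1/2}$. Since $1\le v_1\le2$, we have $q^{\eps-1}\le A_k\le2$.

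Consider the local time of $h^k$. For dyadic $m\le q^2$, (\ref{FT}) and the definition of $\bar v_j$ give
\[
\|\sqrt q\,X_m\|_2\le Cm\sup_{J_k}v_m^{1/2}\le CA_kq^{1-\eps}m^{(1+\eps)/2}.
\]
Since $w$ is fixed, $\sqrt q\,X_m$ has resolution $Cm$ for all $m\ge1$, and $\sqrt q\,X_1\le C$. Three applications of Corollary \ref{upgrade} with $m_0=1$ give $\|X_{q^2}\|_{16}\le CA_kq^{3/2}$.

Let $Q_k$ be the largest dyadic $Q\in[2q,q^{1+\delta}]$ such that $J_k$ avoids $\RR(m)$ for all dyadic $m$ with $4q^2\le m<Q^2$. Apply Proposition \ref{local} with $p=16$ and $Q=Q_k$. Then use (\ref{star}) with $\lambda=(2/A_k)^{\eps/2}$ and $l=2/\eps$. By H\"older's inequality and (\ref{mom}),
\[
\|w^*\|_8\le D_k:=CA_k^{1-\eps}(q/Q_k)^{1/5}.
\]
We have $D_k\ge q^{-2}$, and $K_w$ is a constant. So $w^*/D_k\in\WW(Q_k)$ by (\ref{tame}). Now (\ref{dom}) and Lemma \ref{low} give
\begin{equation}\label{sum}
\limsup_{n\to\infty}\ \sup_c|\nu_{n,c}(w\otimes g)|\le C\sum_k(q/Q_k)^{1/5}\sup_{J_k}u_j .
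\end{equation}

We group the indices by the value $Q$ of $Q_k$. By Lemma \ref{tree}(i), the largest possible value contributes at most $Cq^{-\delta/5}q^{4\eps}$. For any other value, $J_k$ meets $\RR(m)$ with $m=Q^2$ or $m=2Q^2$, and $q^2\le m\le q^{2+2\delta}$. By Lemma \ref{sep}, if $J_k$ and $J_{k'}$ meet the same such $\RR(m)$ and $|k-k'|\ge H+3$, their distance is at least
\[
m^{-1/2+\delta}-4/q\ge q^{\delta-1}=m_j^{(\delta-1)/2}.
\]
So this value contributes at most $C(q/Q)^{1/5}\Sigma_j$. Summing over $Q$, the right side of (\ref{sum}) is at most $C\Sigma_j+Cq^{4\eps-\delta/5}$. It tends to $0$ as $j\to\infty$, by Lemma \ref{tree}(ii).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
(i) The upper bound follows from (\ref{pos}) and Lemma \ref{low}, with $w=1$ and $q=q_0$. Next,
\[
\sqrt n\,\esp[(1_I*\varphi_q)(S_n)]=\int_I\nu_{n,c}(1\otimes\varphi_q)\,dc,
\]
and $|1_I-1_I*\varphi_q|(s)\le C(1+\operatorname{dist}(s,\partial I)/q)^{-2}$. By (\ref{meso}) and (\ref{pos}), the upper limit in $n$ in the statement is at most $C(q^{-\delta/10}+q/\ell)$. Let $\ell\to\infty$ and then $q\to\infty$.

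(ii) Suppose that $f$ is non-lattice. Let $a,b$ be H\"older and bounded by $1$, and let $\hat g\in C_c^\infty(\R)$. Lemma \ref{high} applies to $g-g*\varphi_q$, while
\[
\nu_{n,c}\big(a\otimes b\otimes(g*\varphi_q)\big)=\int g(s)\,\nu_{n,c+s}(a\otimes b\otimes\varphi_q)\,ds .
\]
Using (\ref{meso}) and letting $q\to\infty$, we obtain
\begin{equation}\label{final}
\sup_c\Big|\nu_{n,c}(a\otimes b\otimes g)-\esp[a]\,\esp[b]\,\sqrt n\,p_n(c)\int g\Big|\longrightarrow0 .
\end{equation}
By the upper bound in (i), (\ref{final}) is preserved under uniform limits in $a$ and $b$, and under limits in $g$ for the norm $\sum_{k\in\mathbb Z}\sup_{[k,k+1]}|g|$. A continuous compactly supported $g$ is the limit in this norm of $g*\varphi_\kappa$ as $\kappa\to0$. So (\ref{final}) holds for such $g$ and all continuous $a,b$. By linearity we may take $a,b\ge0$, and squeezing $1_I$ between continuous functions gives (\ref{mllt}).

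Conversely, assume (\ref{mllt}) and let $\xi\ne0$. Approximation by step functions gives (\ref{final}) for $g(s)=e^{i\xi s}1_{[0,2\pi/|\xi|)}(s)$, whose integral is zero. Sum over the $c\in(2\pi/\xi)\mathbb Z$ with $|c|\le k\sqrt n$, bound the remainder by Chebyshev's inequality, and let $k\to\infty$. We find that $\esp[a\,V_\xi^nb]\to0$ for all continuous $a,b$, and hence for all $a,b\in L^2(\mu)$. So $V_\xi$ has no eigenvector.
\end{proof}

\begin{remark}
Lattice observables are exceptional. Let $f_1,f_2$ be centred H\"older functions such that every nontrivial linear combination has positive variance. Then $f_1+tf_2$ is non-lattice for all but countably many $t$.

To see this, consider the $\zeta\in\R^2$ for which $V_\zeta u=e^{i(\zeta_1f_1+\zeta_2f_2)}u\circ T$ has a unimodular eigenfunction $u_\zeta$. Projecting on $u_\zeta$ gives $|\esp[u_\zeta]|^2\le\frac12(1+|\langle V_\zeta^n1,1\rangle|)$ for every $n$. By Corollary \ref{clt} and the Cram\'er--Wold device, if $\zeta\ne0$ is small, the right side is at most $3/4$ for some $n$. Hence $|\langle u_\zeta,u_{\zeta'}\rangle|^2\le3/4$ when $\zeta$ and $\zeta'$ are close and distinct. Since $L^2(\mu)$ is separable, there are only countably many such $\zeta$.
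\end{remark}

\appendix
\section{Matching unstable discs}\label{app}

We prove Lemma \ref{match}. All estimates are uniform on $\Lambda$, and $n$ is large.

If no exponent vanishes, put $\gamma=\chi/4$ and $\omega_k=-\gamma k$. Otherwise put $\gamma=0$ and $\omega_k=(k+k_0)^\theta-k_0^\theta$, with $k_0$ large. In both cases $|\omega_{k+1}-\omega_k|\le\chi/4$. Define
\[
\tau_k=\tau e^{-\gamma k},\quad\ell_k=\tau_k^{-\alpha/100},\quad t_k=\tau_k^{1/4},\quad\kappa_k=\tau_k^{\alpha/5},\quad\varrho=\tau_n^{1/2}.
\]
By (\ref{range}), we have $\tau=e^{-o(n)}$, $\sum_{k\le n}\kappa_k\to0$ and $\tau e^{\omega_k}\le\ell_k\tau_k$ for $k\le n$.

Write $z\sim y$ if $d(T^kz,T^ky)\le t_k$ for $0\le k\le n$ and $d(T^nz,T^ny)\le\varrho$. Let $\mathsf v$ be the volume of a Euclidean ball of radius $\varrho$ and dimension $\dim E^u$. Let $J(z)$ be the Jacobian of $DT^n$ on $E^u(z)$.

\begin{lemma}\label{graph}
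Let $z\in\Lambda$. Let $g_0:E^u(z)\to E^{cs}(z)$ be $C^1$, with $\|Dg_0\|_\infty=o(1)$ and $|g_0(0)|=o(\tau)$. Let $W$ be a disc of diameter $O(\tau)$ such that $\exp_z^{-1}W$ lies in the graph of $g_0$ and contains the part of this graph above the ball of radius $\tau$. Put
\[
W(z)=\{y\in W:\ d(T^ky,T^kz)\le2t_k\text{ for }0\le k\le n\}.
\]
\begin{enumerate}
\item For $y\in W(z)$, we have $d(y,z)=o(\tau)$, and the Jacobian of $T^n|W$ at $y$ is $(1+o(1))J(z)$.
\item The intersection of $T^nW(z)$ with any ball of radius $\varrho$ has volume at most $(1+o(1))\mathsf v$.
\item The set $T^n\{y\in W:\ z\sim y\}$ has volume $(1+o(1))\mathsf v$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the tangent space at $T^kz$, use the norm
\[
\|v\|_{(k)}=\max\Big\{\sup_{j\ge k}e^{\omega_k-\omega_j}|DT^{j-k}\pi^{cs}v|,\ \max_{0\le j\le k}e^{\chi(k-j)}|DT^{j-k}\pi^uv|\Big\}.
\]
In these norms, $DT$ expands $E^u$ by at least $e^\chi$ and has norm at most $e^{\omega_{k+1}-\omega_k}$ on $E^{cs}$. By (\ref{A3}) or (\ref{hyp}), we have $\frac12|v|\le\|v\|_{(k)}\le\ell_k|v|$ for $k\le n$, and $\|v\|_{(0)}\le C|v|$.

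Write $T$ in exponential charts at $T^kz$ and $T^{k+1}z$, and cut off its nonlinear part between the radii $3t_k$ and $6t_k$. This gives a globally defined map $F_k$ between the tangent spaces. In the adapted norms, its derivative differs from $DT(T^kz)$ by at most $C\ell_{k+1}t_k^\alpha\le\kappa_k$.

The maps $F_k$ therefore send the graph of $g_0$ successively onto graphs of $C^1$ maps $g_k:E^u(T^kz)\to E^{cs}(T^kz)$. In the adapted norms, the slopes $\lambda_k=\|Dg_k\|_\infty\le1$ and the heights $b_k=\|g_k(0)\|_{(k)}$ satisfy
\[
\lambda_{k+1}\le\frac{e^{\chi/4}\lambda_k+\kappa_k}{e^\chi-\kappa_k}\le e^{-\chi/2}\lambda_k+\kappa_k,\qquad
b_{k+1}\le(e^{\omega_{k+1}-\omega_k}+2\kappa_k)\,b_k .
\]
Hence $b_k\le2b_0e^{\omega_k}$ and $\lambda_n\le e^{-\chi n/2}+C\kappa_n$. The Riemannian slope of $g_n$ is at most $2\ell_n\lambda_n=o(1)$.

Let $v_k=(u_k,g_k(u_k))$ be an orbit of $(F_k)$ on these graphs. Then $\|v_k\|_{(k)}\le\|u_k\|_{(k)}+b_k$, and so $\|u_k\|_{(k)}\le e^{-\chi/2}\|u_{k+1}\|_{(k+1)}+\kappa_kb_k$. Iterating, we get
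\begin{equation}\label{orb}
|v_k|\le2e^{-\chi(n-k)/2}\ell_n|v_n|+6b_0e^{\omega_k}.
\end{equation}

A point $y\in W(z)$ gives such an orbit, with $\ell_n|v_n|\le1$. So (\ref{orb}) yields $|v_0|=o(\tau)$. The Jacobian of $u_k\mapsto u_{k+1}$ equals that of $DT|E^u(T^kz)$ up to a factor $1+O(\kappa_k)$, and the first and last graphs have Riemannian slope $o(1)$. This proves (i).

Assertion (ii) holds because $T^nW(z)$ lies, in the chart, on a graph of slope $o(1)$.

Conversely, let $v_n$ be a point of the last graph with $|v_n|\le\varrho$. Then (\ref{orb}) gives $|v_0|=o(\tau)$ and $|v_k|\le2\tau_n^{0.49}+\tau_k^{0.99}\le t_k$. So $(v_k)$ is the true orbit of a point $y\in W$ with $z\sim y$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{match}]
Let $D$ be the unstable ball of radius $\tau$ about $x$. Let $W,W'$ be the unstable balls of radius $3\tau$ about $x,x'$. Their tangent spaces are $o(1)$-close to $E^u(x)$, and $d(x,x')=o(\tau)$. So both discs satisfy the hypotheses of Lemma \ref{graph} at every $z\in D\cap\Lambda$, the local graphs being extended by a cutoff. On $(D\cap\Lambda)\times W'$, consider the measure
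\[
1_{\{z\sim y\}}\,\frac{J(z)}{\mathsf v}\,dz\,dy .
\]
By (i) and (iii) for $W'$, its first marginal has density $1+o(1)$ on $D\cap\Lambda$.

Suppose that $z_0\sim y$ for some $z_0\in D\cap\Lambda$. Then every $z\in D\cap\Lambda$ with $z\sim y$ lies in $W(z_0)$, and $T^nz$ lies within $\varrho$ of $T^ny$. By (i) and (ii) for $W$, the second marginal has density at most $1+o(1)$.

By (i), $d(z,y)=o(\tau)$ on the support. So, up to a fraction $o(1)$ of the volume of $D$, the second marginal is carried by the unstable ball of radius $\tau$ about $x'$. Restrict $y$ to this ball and divide by $(1+o(1))\operatorname{vol}D$. The resulting measure has the required properties.
\end{proof}

\end{document}
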